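\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tk}{{\mathbf k}}
\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Ll}{{\mathfrak l}}
\newcommand{\Lz}{{\mathfrak z}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\rc}{{\mathrm c}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\Fq}{{\mathbb F_q}}
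\newcommand{\Ql}{{\bar{\mathbb Q}_\ell}}
\newcommand{\Fl}{{\bar{\mathbb F}_\ell}}
\newcommand{\ind}{{\mathbf I}}
\newcommand{\res}{{\mathbf R}}
\newcommand{\lres}{{{}'\mathbf R}}
\newcommand{\id}{{\mathrm{id}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Nilpotent cones in arbitrary characteristic]{Nilpotent cones in reductive Lie algebras and their duals in arbitrary characteristic and the generalized Springer correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p>0$. We show that the equivariant derived category of the nilpotent cone in the Lie algebra of $G$, or in its dual, is an explicit direct summand of the corresponding category over $\bC$. There is no restriction on $G$ or $p$, and the coefficients may have any characteristic other than $p$. In particular, we obtain the generalized Springer correspondence in this generality, and a proof without case analysis that the number of nilpotent orbits is finite.
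\end{abstract}

\section{Introduction}
Fix an algebraically closed field $\tk$ of characteristic $p>0$ and a prime $\ell\ne p$, and let $\Lambda$ be $\Ql$ or $\Fl$. Let $G$ be a connected reductive group over $\tk$ with Lie algebra $\Lg$ and Weyl group $W$. Let $V$ be $\Lg$ or $\Lg^*$. The nilpotent elements of $\Lg^*$ are those which vanish on the Lie algebra of some Borel subgroup (see \cite{KW}). Write $\fA_V$ for the set of isomorphism classes of pairs consisting of a nilpotent orbit in $V$ and an irreducible $G$-equivariant $\Lambda$-local system on it.

When $p=2$, $\Lambda=\Ql$ and $G$ is simply connected of type $B$, $C$ or $D$, Xue \cite{X1} proved that the Springer correspondence is a bijection from $\Irr W$ to $\fA_{\Lg^*}$. The analogue for $\Lg$ is in \cite{X2}, and both maps are computed in \cite{X3}. For exceptional groups in bad characteristic see \cite{Sp1,HS,X5}. These results concern $\Ql$-sheaves and rely on the classification of the nilpotent orbits. The generalized Springer correspondence is due to Lusztig \cite{Lu1}. For complex groups it was extended to modular coefficients by Achar, Henderson, Juteau and Riche \cite{AHJR1,AHJR3}.

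We treat all $G$, $p$, $V$ and $\Lambda$, and we determine the whole equivariant derived category of the nilpotent cone of $V$. For a Levi subgroup $L$, let $f(L)$ be the determinant of its Cartan matrix, with $f(L)=1$ for a torus. Over $\bC$, the simple equivariant perverse sheaves on the nilpotent cone fall into series indexed by cuspidal data $(L,F_L)$. Our main result (Theorem \ref{main}) is that the series with $p\nmid f(L)$ generate a direct summand of the equivariant derived category over $\bC$, and that nearby cycles give a t-exact equivalence from this summand to the equivariant derived category of the nilpotent cone of $V$. This yields a bijection
\[
\fA_V\ \longleftrightarrow\bigsqcup_{(L,F_L),\ p\nmid f(L)}\Irr\Lambda[N_G(L)/L].
\]
For classical groups with $p=2$ and $\Lambda=\Ql$ only the maximal torus contributes, which recovers the bijectivity proved in \cite{X1}. It also follows that the categories for $\Lg$ and $\Lg^*$ are always equivalent, although the numbers of orbits can differ. For $G_2$, $F_4$ and $E_8$ they do not depend on $p$ at all. No classification in characteristic $p$ is used. In particular the finiteness of the number of nilpotent orbits, previously established case by case (see \cite{HS,LS,X4}), receives a uniform proof in Corollary \ref{finite}.

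The strategy of Section 3 is taken from Gaitsgory and Raskin \cite{GR}. They show that a specialization functor for sheaves on $\mathrm{Bun}_G$ is a Verdier quotient by proving, with a compactification, that the diagonal is locally acyclic. The use of the Jordan decomposition to control cuspidal sheaves goes back to Lusztig \cite{Lu2} and Mirkovi\'c \cite{M}. Kato \cite{K} compared Springer correspondences through a different deformation, within characteristic 2. For modular coefficients, decompositions of the category over $\bC$ are derived in \cite{AHJR4} from Mautner's cleanness conjecture, which we do not need.

\section{nearby cycles}
In this section we place the nilpotent cones in a family of mixed characteristic and show that restriction to them commutes with nearby cycles.

\subsection{}\label{ss-psi}
Let $R$ be the ring of Witt vectors of $\tk$ and $K$ an algebraic closure of its fraction field. Let $X$ be a scheme or a quotient stack of finite type over $R$. We write $D(X_K)$ and $D(X_\tk)$ for the bounded derived categories of constructible $\Lambda$-sheaves on its geometric fibres. On a stack we use the perverse t-structure and the Verdier duality $\bD$ of the stack. The word ``sheaf'' alone refers to the ordinary t-structure. Tate twists are ignored. Nearby cycles, taken over the integral closure of $R$ in $K$, give a functor $\Psi:D(X_K)\to D(X_\tk)$ with the following properties.
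\begin{enumerate}
\item[(a)] $\Psi$ is t-exact for the perverse t-structure and has bounded amplitude for the ordinary one. It commutes with $\bD$, external products, smooth pullback, proper direct image and change of coefficients (\cite[\S4]{Il}, \cite{HaS}; see \cite{GR} for stacks).
\item[(b)] Let $\Gm$ act on an affine $X$, with fixed locus and attractor $X^0\xleftarrow{\rho}X^+\xrightarrow{\mu}X$. On finite extensions of $\Gm$-equivariant complexes, the hyperbolic localization functors $\rho_!\mu^*$ and $\rho_*\mu^!$ commute with $\Psi$ through the base change maps (\cite[Corollary to Theorem B]{R}).
\end{enumerate}
Statement (b) is proved in \cite{R} for torsion coefficients, and the adic case follows by reduction. We call a complex $F$ on $X$ \emph{locally acyclic} if the natural map $F_\tk\to\Psi F_K$ is an isomorphism. This property is local, and it is preserved by smooth pullback and proper direct image.

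\subsection{}
From now on $G$ denotes the split reductive group scheme over $R$ with the given root datum, and $T\subset B$ are a split maximal torus and a Borel subgroup. By a \emph{lattice} we mean a representation $V$ of $G$ on a finite free $R$-module, with an isomorphism of representations $V_K\cong\Lg_K$. The action factors through the adjoint group $G_{ad}$. Both $\Lg$ and $\Lg^*$ are lattices, the second by means of a nondegenerate invariant form on $\Lg_K$. Until the end of \ref{ss-support}, $V$ is any lattice.

Let $V^+$ be the sum of the positive root spaces, and let $\cN=\cN_V$ be the image of the proper map $G\times^BV^+\to V$. Then $\cN_K$ is the nilpotent cone of $\Lg_K$. For $V=\Lg$ or $\Lg^*$, $\cN_\tk$ is the set of nilpotent elements of $V_\tk$.

Parabolic and Levi subgroups $P\supset L$ are taken to be standard. Let $V_P$ (resp.\ $V_L$) be the sum of the zero weight space and the root spaces for the roots of $P$ (resp.\ $L$), and let $\rho:V_P\to V_L$ be the projection. Then $V_L$ is a lattice for $L$, equal to $\Ll$ or $\Ll^*$ if $V$ is $\Lg$ or $\Lg^*$. We write $\cN_L$ for $\cN_{V_L}$. Let $\Lz\subset V$ be the intersection of $V$ with the centre of $\Lg_K$.

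\begin{lemma}\label{cone}
$\mathrm{(i)}$ In either geometric fibre, if $z$ is fixed by $G$ and $x,x+z\in\cN$, then $z=0$.

$\mathrm{(ii)}$ As sets, $V_P\cap\cN=\rho^{-1}(\cN_L)$.

$\mathrm{(iii)}$ The addition map $\Lz\times\cN\to V$ is finite.

$\mathrm{(iv)}$ Let $V,V'$ be lattices for groups with the same adjoint group. A map of $G_{ad}$-modules $V\to V'$ which is bijective on each root space induces a finite map $\cN_V\to\cN_{V'}$, which is an isomorphism over $K$.
\end{lemma}
\begin{proof}
The orbit closure of any point of $\cN$ contains $0$. In (i), the closure of $G(x+z)$ therefore contains $z$. So $z\in\cN$, and $0$ lies in the closure of $Gz=\{z\}$.

In (ii), the inclusion $\supset$ follows from $\rho^{-1}(V_L^+)=V^+$. If $x\in V_P\cap\cN$, then $y=\rho(x)$ lies in the closure of $Gx$, hence in $\cN$. The maximal central torus of $L$ fixes $y$, so it has a fixed point on the nonempty projective variety $\{gB\mid y\in gV^+\}$. Such a point has the form $lwB$ with $l\in L$ and $w\in W$. Thus $l^{-1}y\in V_L\cap wV^+\subset\cN_L$.

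A $\Gm$-equivariant map of affine cones over $R$ is finite if, in each fibre, only the vertex maps to the vertex. Hence (iii) follows from (i). So does (iv), since the kernel in each fibre has only the weight $0$ and so consists of fixed vectors.
\end{proof}

\subsection{}\label{ss-ind}
Consider the maps $[V/G]\xleftarrow{\mu}[V_P/P]\xrightarrow{\rho}[V_L/L]$. Here $\mu$ is proper and $\rho$ is smooth of relative dimension $0$. On either geometric fibre, the induction functor $\ind_L=\mu_*\rho^*$ has right adjoint $\res_L=\rho_*\mu^!$ and left adjoint $\lres_L=\rho_!\mu^*$. Up to shift, $\res_L$ and $\lres_L$ are hyperbolic localizations for a central cocharacter of $L$. By \ref{ss-psi}, all three functors commute with $\Psi$. By Lemma \ref{cone} (ii), they restrict to functors between the categories
\[
\cC=\cC_G=D([\cN_K/G_K]),\qquad \cD=\cD_G=D([\cN_\tk/G_\tk])
\]
and their analogues for $L$. Let $\cK=\cK_G$ be the kernel of $\Psi:\cC\to\cD$.

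Since $\cN_K$ has finitely many orbits, the comparison theorems identify $\cC$ with the equivariant derived category of the complex nilpotent cone. The functors $\ind_L$, $\res_L$ and $\lres_L$ are t-exact on the categories $\cC$. A simple perverse sheaf $F$ is \emph{cuspidal} if $\res_LF=0$ for all $L\neq G$. A \emph{cuspidal datum} is a pair $(L,F_L)$ with $F_L\in\cC_L$ cuspidal, taken up to conjugacy. Its \emph{series} is the set of simple quotients of $\ind_LF_L$. We use the generalized Springer correspondence over $\bC$ (\cite{Lu1}, \cite[Theorem 1.1]{AHJR3}): the series partition the set of simple perverse sheaves in $\cC$, and the series of $(L,F_L)$ is in canonical bijection with $\Irr\Lambda[N_G(L)/L]$.

For $e\in\cN_K$, let $A(e)$ be the component group of $Z_{G_K}(e)$. If $t\in\Gm$ acts on $\cN_K$ by $t^2$, then by the Jacobson--Morozov theorem the stabilizer of $e$ in $G_K\times\Gm$ is $Z_{G_K}(e)\rtimes\Gm$. Its component group is again $A(e)$. In particular, the simple perverse sheaves in $\cC$ are equivariant for this action.

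\subsection{}
Let $S_L$ be the set of $x\in\Ll_K$ whose semisimple part has centralizer $L_K$ in $G_K$, and put $Y_L=G_KS_L$. For $L$ running over the conjugacy classes of Levi subgroups, the $Y_L$ partition $\Lg_K$ into locally closed subsets. We have $Y_G=\Lz_K+\cN_K$. Let $\Gm$ act on $V$ by scalars.

\begin{lemma}\label{resolve}
Let $F$ be a $G_K\times\Gm$-equivariant sheaf on $\Lg_K$ which vanishes outside $Y_L$. There is an exact sequence of sheaves
\[
0\to F'\to\ind_LE\to F\to0,
\]
where $F'$ is of the same kind as $F$, and $E$ is an $L_K\times\Gm$-equivariant sheaf on $\Ll_K$ which vanishes outside $S_L$.
\end{lemma}
\begin{proof}
We work over $K$. Let $E$ be the extension by zero of $F|_{S_L}$. For $x\in S_L$, the unipotent radical of $P$ acts simply transitively on $\rho^{-1}(x)$. So $G\times^P\rho^{-1}(S_L)=G\times^LS_L$. The map $\pi$ from this variety to $Y_L$ is a Galois covering with group $N_G(L)/L$. Hence $\ind_LE$ is the extension by zero of $\pi_!\pi^*F$, and the trace map to $F$ is surjective.
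\end{proof}

\begin{proposition}\label{restrict}
For $F\in D([V_K/(G_K\times\Gm)])$, the natural map $(\Psi F)|_{\cN_\tk}\to\Psi(F|_{\cN_K})$ is an isomorphism.
\end{proposition}
\begin{proof}
It suffices to show that if $F$ vanishes on $\cN_K$, then $\Psi F$ vanishes on $\cN_\tk$. We use induction on the semisimple rank. We may assume that $F$ is a sheaf which vanishes outside one $Y_L$.

Suppose $L\neq G$, and apply Lemma \ref{resolve}. Since $S_L$ does not meet $\cN_{L,K}$, the induction hypothesis shows that $\Psi E$ vanishes on $\cN_{L,\tk}$. By Lemma \ref{cone} (ii), $\Psi\ind_LE=\ind_L\Psi E$ vanishes on $\cN_\tk$. So $(\Psi F)|_{\cN_\tk}\cong(\Psi F')|_{\cN_\tk}[1]$. Repeating this with $F'$, and using that $\Psi$ has bounded amplitude, we get $(\Psi F)|_{\cN_\tk}=0$.

Suppose $L=G$. Then $F$ is the direct image of a sheaf $F_1$ on $\Lz_K\times\cN_K$ under the addition map. By Lemma \ref{cone} (i) and (iii), it is enough to show that $\Psi F_1$ vanishes on $0\times\cN_\tk$. We may assume that $F_1$ vanishes outside $\Lz_K\times G_Ke$ for some $e$.

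On $\Lz_K\times G_Ke$, consider the two $\Gm$-actions $(z,x)\mapsto(t^2z,t^2x)$ and $(z,x)\mapsto(t^2z,x)$. For either of them, a $G_K\times\Gm$-equivariant sheaf amounts to a sheaf on $\Lz_K\times\{e\}$ with commuting actions of $A(e)$ and $\Gm$, by the last paragraph of \ref{ss-ind}. Hence $F_1$ is equivariant for the second action. The inverse of that action on $\Lz\times\cN$ has fixed locus and attractor both equal to $0\times\cN$. So \ref{ss-psi} (b) gives $(\Psi F_1)|_{0\times\cN_\tk}=\Psi(F_1|_{0\times\cN_K})=0$.
\end{proof}

\section{the diagonal}
In this section we show that $\cD$ is the quotient of $\cC$ by $\cK$.

\subsection{}
Let $\Delta$ be the diagonal of $[V/G]$ and put $Q=\Delta_!\Lambda$. The pullback of $Q$ to $V\times V$ is $a_!\Lambda$, where $a:G\times V\to V\times V$ sends $(g,x)$ to $(gx,x)$.

\begin{proposition}\label{acyclic}
The complex $Q$ is locally acyclic.
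\end{proposition}
\begin{proof}
Let $\bar G$ be the wonderful compactification of $G_{ad}$ over $R$ (see \cite{Li}). It is smooth and projective, and it contains an open subscheme $\Omega=U^-\times\bA^r\times U$ which meets $G_{ad}$ in the big cell $U^-\times T_{ad}\times U$. Here $T_{ad}$ is embedded in $\bA^r$ by the inverses of the simple roots. The translates of $\Omega$ under $G(R)\times G(R)$ cover $\bar G$.

Let $j:G\to\bar G$ be the natural map. We claim that $j_!\Lambda$ is locally acyclic. By equivariance it suffices to check this on $\Omega$, hence for the map $T\to\bA^r$. Choose a smooth fan in $X_*(T)\otimes\mathbb R$ whose support is the inverse image of the cone defining $\bA^r$. It gives a smooth toric $R$-scheme $X\supset T$ and a proper map $X\to\bA^r$. The extension by zero of $\Lambda_T$ to $X$ has a finite resolution by sums of constant sheaves on intersections of boundary divisors, which are smooth over $R$. So it is locally acyclic, and the claim follows.

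Next, the map sending $g\in G_{ad}$ to its graph $\{(gx,x)\}$ extends to a morphism from $\bar G$ to the Grassmannian of $V\oplus V$. Indeed, by equivariance and density it suffices to extend it from $T_{ad}$ to $\bA^r$. On the space of weight $\alpha$, the graph of $t$ consists of the vectors $(\alpha(t)x,x)$, or equally of the vectors $(x,\alpha(t)^{-1}x)$. As $\alpha$ is a root or zero, one of $\alpha^{\pm1}$ is regular on $\bA^r$.

Let $Z\subset\bar G\times V\times V$ be the resulting vector bundle over $\bar G$. The projection $b:Z\to\bar G$ is smooth, and $\pi:Z\to V\times V$ is proper. By base change $a_!\Lambda=\pi_*b^*j_!\Lambda$, so this complex is locally acyclic.
\end{proof}

\subsection{}
Put $\cX=[\cN/G]$. On either geometric fibre let $u=\Delta_{\cX*}\omega_\cX$, where $\omega_\cX$ is the dualizing complex. Then $\bD u$ is the restriction of $Q$ to $\cX\times\cX$. The complex $Q$ is equivariant for scalar multiplication on $V\oplus V$, which is a lattice for $G\times G$. Propositions \ref{restrict} and \ref{acyclic} therefore give
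\begin{equation}\label{unit}
\Psi u_K\cong u_\tk.
\end{equation}

\begin{proposition}\label{quotient}
$\mathrm{(i)}$ $\Psi$ induces an equivalence $\cC/\cK\to\cD$.

$\mathrm{(ii)}$ $\Psi$ gives a bijection from the isomorphism classes of simple perverse sheaves in $\cC$ which are not in $\cK$ to those of simple perverse sheaves in $\cD$.
\end{proposition}
\begin{proof}
(i) We regard $\cC$ and $\cD$ as $\Lambda$-linear stable $\infty$-categories. By the K\"unneth formula, $\boxtimes$ identifies $\cC\otimes\cC$ with the thick subcategory of $D(\cX_K\times\cX_K)$ generated by external products, and likewise for $\cD$. This subcategory is all of $D(\cX_K\times\cX_K)$, because there are finitely many orbits and an irreducible equivariant local system on a product of two orbits is an external product. So $u_K\in\cC\otimes\cC$. By \eqref{unit}, $u_\tk\cong(\Psi\otimes\Psi)u_K$ lies in $\cD\otimes\cD$.

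An object $w\in\cC\otimes\cC$ defines a continuous endofunctor $\Phi_w$ of the ind-completion $\Ind\cC$ by
\[
\RHom(F',\Phi_wF)=\RHom(\bD F\boxtimes F',w),\qquad F,F'\in\cC.
\]
The same applies to $\cD$. Since $\RHom(\bD F\otimes F',\omega)=\RHom(F',F)$, both $\Phi_{u_K}$ and $\Phi_{u_\tk}$ are identity functors. For $w=F_1\boxtimes F_2$ we have $\Phi_w=\RHom(\bD F_1,-)\otimes F_2$.

Extend $\Psi$ continuously to the ind-completions. It preserves compact objects, so its right adjoint $\Psi^R$ is continuous. As $\Psi$ commutes with $\bD$, the last formula gives $\Phi_{(\Psi\otimes\Psi)w}\cong\Psi\Phi_w\Psi^R$ for $w=F_1\boxtimes F_2$, naturally in $F_1$ and $F_2$. Hence this holds for all $w$. Taking $w=u_K$, we obtain $\Psi\Psi^R\cong\id$. The existence of any such isomorphism implies that the counit is invertible (\cite[Lemma A1.1.1]{Jo}). Thus $\Psi^R$ is fully faithful.

The perverse t-structure extends to a right complete t-structure on $\Ind\cC$, whose heart consists of the ind-perverse sheaves (\cite[\S2]{AGH}). The functor $\Psi$ remains t-exact, so $\Psi^R$ is left t-exact. For $F\in\cC$, the fibre $J$ of $F\to\Psi^R\Psi F$ is therefore bounded below, and $\Psi J=0$. Each perverse cohomology object of $J$ is the union of its subobjects of finite length, and these are killed by $\Psi$. Since $J$ is the colimit of its truncations $\tau_{\le n}J$, we get $J\in\Ind\cK$. On the other hand, $\Psi^R\Psi F$ is right orthogonal to $\Ind\cK$. By Neeman's localization theorem \cite{N}, for $F'\in\cC$ we have
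\[
\Hom_{\cC/\cK}(F',F)=\Hom(F',\Psi^R\Psi F)=\Hom(\Psi F',\Psi F).
\]
So $\cC/\cK\to\cD$ is fully faithful. As $\Psi^R$ is conservative, every object of $\cD$ is a direct summand of an object of the essential image. This image is stable under perverse truncation. It thus has a bounded t-structure, and hence is idempotent complete (\cite[\S2]{AGH}). So it equals $\cD$.

(ii) By (i) and t-exactness, every perverse sheaf in $\cD$ is $\Psi F'$ for some perverse $F'$. Let $F\notin\cK$ be simple. A nonzero map $\phi:\Psi F'\to\Psi F$ is represented by a diagram $F'\leftarrow F''\to F$ in which the first arrow has cone in $\cK$. Applying ${}^pH^0$, we may assume that $F''$ is perverse. The second arrow is nonzero, hence surjective, so $\phi$ is surjective. Thus $\Psi F$ is simple.

If $F'$ is also simple and $\phi$ is invertible, then $F''$ has exactly one composition factor outside $\cK$, so $F'\cong F$. Finally, if $F'$ is perverse and $\Psi F'$ is simple, then $\Psi F'$ is the image of a composition factor of $F'$.
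\end{proof}

\begin{corollary}\label{finite}
For every lattice $V$, the group $G_\tk$ has finitely many orbits on $\cN_\tk$.
\end{corollary}
\begin{proof}
Distinct orbits give non-isomorphic simple perverse sheaves, and by Proposition \ref{quotient} (ii) there are only finitely many of these.
\end{proof}

It also follows from Proposition \ref{quotient} that $\ind_L$, $\res_L$ and $\lres_L$ are t-exact on the categories $\cD$.

\section{cuspidal sheaves}
In this section we study which cuspidal sheaves lie in $\cK$.

\subsection{}\label{ss-support}
We first locate the support of cuspidal objects in characteristic $p$.

\begin{proposition}\label{support}
Assume $G$ is semisimple. Let $M\in D([V_\tk/G_\tk])$ satisfy $\res_LM=0$ for all $L\neq G$. Then $M$ is supported on $\cN_\tk$.
\end{proposition}
\begin{proof}
Let $x\in V_\tk\setminus\cN_\tk$, viewed as a map $\Spec\tk\to[V_\tk/G_\tk]$. For a complex $F$ on $[V_K/G_K]^2$, put
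\[
h(F)=\RHom((x\times\id)^*\Psi F,M).
\]
By Proposition \ref{acyclic} and base change, $h(Q_K)=\RHom(x_!\Lambda,M)=x^!M$. We show that this is zero.

The stalks of $Q_K$ vanish except at pairs of conjugate elements. So $Q_K$ is a finite extension of shifts of $G_K^2\times\Gm$-equivariant sheaves $F$, each vanishing outside some $Y_L\times Y_L$. If $L=G$, then $Y_L=\cN_K$, so $(x\times\id)^*\Psi F=0$.

If $L\neq G$, apply Lemma \ref{resolve} to $G\times G$. The complex $(x\times\id)^*\ind_{L\times L}\Psi E$ lies in the image of $\ind_L$, so it is left orthogonal to $M$. Hence $h(F)\cong h(F')[-1]$. The complexes $h(F')$, for sheaves $F'$, are uniformly bounded below. Iterating gives $h(F)=0$.
\end{proof}

\subsection{}\label{ss-reduce}
In the rest of the paper $V$ is $\Lg$ or $\Lg^*$. By Lemma \ref{cone} (iv), the condition $\Psi F=0$ is unchanged when we replace $G$ by the simply connected cover of its derived group. A cuspidal sheaf then becomes an external product of cuspidal sheaves for the simple factors. So until the end of this section we assume that $G$ is almost simple and simply connected.

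\begin{proposition}\label{vanish}
If $p\mid f(G)$, then $\Psi F=0$ for every cuspidal $F\in\cC$.
\end{proposition}
\begin{proof}
The map $\Lg_\tk\to\Lg_{ad,\tk}$ is bijective on root spaces, and it is given by the Cartan matrix on the zero weight spaces. So its kernel and cokernel are nonzero trivial $G_\tk$-modules. If $V=\Lg^*$, we may replace $V$ by $\Lg_{ad}^*$, by Lemma \ref{cone} (iv). In both cases $V_\tk$ then contains a fixed vector $z\ne0$.

Let $M=\Psi F$, so that $\res_LM=0$ for all $L\neq G$. Translation by $z$ commutes with each $\res_L$. By Proposition \ref{support}, the translate of $M$ is supported on $\cN_\tk$, as is $M$ itself. Lemma \ref{cone} (i) now shows that $M=0$.
\end{proof}

\subsection{}
In this subsection $\Lambda=\Ql$. Let $\rc\subset\cN_K$ be an orbit, and let $\lambda$ be the cocharacter of $T$ given by its weighted Dynkin diagram. Let $V_i$ be the weight spaces of $\lambda$ and $G_0$ its centralizer. Then $\rc_2=\rc\cap V_{2,K}$ is the open $G_{0,K}$-orbit in $V_{2,K}$. Restriction identifies equivariant local systems on $\rc$ with those on $\rc_2$.

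We call such a local system \emph{unramified} if, after a finite extension of $R$, there is an open subscheme $\cU\subset V_2$ with $\cU_\tk\neq\emptyset$ and $\cU_K\subset\rc_2$ such that the local system extends from $\cU_K$ to $\cU$. Tensor products of unramified local systems are unramified. A local system whose monodromy group has order prime to $p$ is unramified, by Abhyankar's lemma applied at the generic point of $V_{2,\tk}$.

\begin{lemma}\label{unram}
If $\cL\neq0$ is unramified, then $\Psi\,IC(\rc,\cL)\neq0$.
\end{lemma}
\begin{proof}
Let $t\in\Gm$ act on $V$ by $t^{-2}\lambda(t)$. The complex $F=IC(\rc,\cL)$ is equivariant for this action. The fixed locus is $V_2$ and the attractor is $\bigoplus_{i\ge2}V_i$. The inverse image of $\rc_2$ in the attractor is an affine space bundle contained in $\rc$. So the hyperbolic localization $\rho_!\mu^*F$ restricts on $\rc_2$ to a shift of $\cL$. Its nearby cycles are therefore nonzero on $\cU_\tk$. By \ref{ss-psi} (b), $\Psi F\neq0$.
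\end{proof}

We use the following facts from the classification of cuspidal $\Ql$-sheaves in characteristic $0$ (\cite[\S\S10--15]{Lu1}, \cite{Sp2}).
\begin{enumerate}
\item[(a)] If $(L,F_L)$ is a cuspidal datum, then every prime dividing $f(L)$ divides $f(G)$.
\item[(b)] The monodromy group of a cuspidal local system is cyclic of order $n$ in type $A_{n-1}$, and is a $2$-group in types $B$, $C$, $D$. In the exceptional types the local system has rank one and lives on $G_2(a_1)$, $F_4(a_3)$, $E_6(a_3)$, $E_7(a_5)$ or $E_8(a_7)$. The group $A(e)$ is then $S_3$, $S_4$, $S_2\times\mathbb Z/3$, $S_3\times\mathbb Z/2$ or $S_5$ respectively.
\end{enumerate}

\begin{proposition}\label{survive}
If $p\nmid f(G)$, then $\Psi F\neq0$ for every cuspidal $\Ql$-sheaf $F\in\cC$.
\end{proposition}
\begin{proof}
We show that the cuspidal local system is unramified. By (b), its monodromy group has order prime to $p$ unless $p=2$ and $G$ is of type $G_2$, $F_4$, $E_6$ or $E_8$. In these four cases the component group in $G_{ad}$ is $S_3$, $S_4$, $S_2$ or $S_5$, and it suffices to show that its sign character is unramified.

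For this it is enough to find a finite \'etale covering of an open subscheme of $V_2$ meeting the special fibre, which is equivariant for the image of $G_0$ in $G_{ad}$ and whose monodromy over $K$ contains an odd permutation. Indeed, the sign local system of such a covering corresponds to a nontrivial character of the symmetric group, and there is only one.

The weighted Dynkin diagrams give the following description of $V_2$, as a module for the simply connected cover of the derived group of $G_0$.
\[
\begin{array}{c|c|l}
G&\text{type of }G_0&V_2\\ \hline
G_2&A_1&\text{binary cubic forms}\\
F_4&A_1A_2&\Hom(R^2,H),\quad H\text{ a lattice in }S^2K^3\\
E_6&3A_1&\Hom(R^2,H)\oplus R^2\oplus R^2,\quad H=R^2\otimes R^2\\
E_8&A_3A_4&\Hom(R^4,H),\quad H=\wedge^2R^5
\end{array}
\]
The centre of $G_0$ acts on the summands by distinct characters. Except in type $F_4$ the summands are irreducible modulo $2$, so the integral structures are as stated for both $\Lg$ and $\Lg^*$. In type $F_4$, after scaling, $H$ lies between the Weyl module and the dual Weyl module. Their quotient is simple, so $H$ is the module of symmetric $3\times3$ matrices or that of ternary quadratic forms.

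In type $G_2$ we take the zero scheme of the cubic form in $\bP^1$. This covering is \'etale over the point $xy(x+y)$ of the special fibre, and has monodromy $S_3$ over $K$.

In the other cases we define $X\subset\bP(H)$ as follows. In type $E_8$ it is the Grassmannian of planes, and in type $E_6$ the quadric $\det=0$. In type $F_4$ it is the cubic defined by the determinant or by the half-discriminant. Modulo $2$ these two cubics are
\[
a_1a_2a_3+\sum a_ib_i^2\qquad\text{and}\qquad b_1b_2b_3+\sum a_ib_i^2.
\]
Both are irreducible, being linear in $a_1$ with coprime coefficients. Thus $X$ is flat over $R$ with geometrically integral fibres. Its codimension and degree $(c,d)$ are $(3,5)$, $(1,2)$ and $(1,3)$ in types $E_8$, $E_6$ and $F_4$.

A general element of $V_2$ gives a linear embedding $\bP^c\to\bP(H)$, and we take the inverse image of $X$. By Bertini's theorem, this is a finite \'etale covering of degree $d$ over an open subscheme of $V_2$ meeting the special fibre. Over $K$ its monodromy is $S_d$, by the uniform position principle (\cite[III, \S1]{ACGH}). It is equivariant by construction.
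\end{proof}

The coverings in types $G_2$, $F_4$ and $E_8$ are familiar from the parametrization of cubic, quartic and quintic fields (see \cite{WY}).

\section{Springer correspondence}
In this section $G$ is any split connected reductive group. We determine $\cK$, show that it is a direct summand of $\cC$, and deduce the main theorem.

\subsection{}
Choose a closed embedding $G\subset GL_N$ over $R$. Its Chern classes $c_1,\dots,c_N$ give natural maps $F\to F[2i]$ on $\cC$ and $\cD$, compatible with $\Psi$. We call an object \emph{small} if every $c_i$ acts nilpotently on it.

\begin{lemma}\label{small}
$\mathrm{(i)}$ If $C\in\cC$ is small and $M\in\cD$, then $\bigoplus_n\Ext^n(\Psi C,M)$ is finite-dimensional.

$\mathrm{(ii)}$ For a perverse sheaf $F\in\cC$ and $n\geq0$, there is a map $C\to F$ with $C$ small whose cone lies in perverse degrees $<-n$.
\end{lemma}
\begin{proof}
(i) The Leray spectral sequence for the representable map $\cX_\tk\to BGL_N$ shows that this space is finitely generated over $H^*(BGL_N)=\Lambda[c_1,\dots,c_N]$. Each $c_i$ acts nilpotently on it.

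(ii) The class $c_1$ acts nilpotently on the fibre of $c_1^m:F\to F[2m]$. Repeat this construction with $c_2,\dots,c_N$ in turn; nilpotence of the earlier classes is preserved under taking fibres. For $m$ large the result has the required property.
\end{proof}

\subsection{}\label{ss-kernel}
Let $F$ belong to the series of $(L,F_L)$. Then $F$ is a quotient of $\ind_LF_L$, and by adjunction $F_L$ is a subobject of $\res_LF$. Hence
\begin{equation}\label{series}
\Psi F=0\iff\Psi F_L=0.
\end{equation}

\begin{proposition}\label{equiv}
If $p\nmid f(G)$, then $\Psi:\cC\to\cD$ is an equivalence.
\end{proposition}
\begin{proof}
By Proposition \ref{quotient} it suffices to show that $\Psi F\ne0$ for every simple perverse sheaf $F$. Suppose first that $\Lambda=\Ql$. By fact (a) before Proposition \ref{survive}, every cuspidal datum satisfies $p\nmid f(L)$. So the assertion follows from \eqref{series}, \ref{ss-reduce} and Proposition \ref{survive}.

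Now let $\Lambda=\Fl$. Let $y$ be a point of $\cN_K$, viewed as a map $\Spec K\to\cX_K$. The object $y_!\Lambda$ is small, since $y^*c_i=0$. By Lemma \ref{small} (i), the Euler characteristic $\chi\RHom(\Psi y_!\Lambda,\Psi F)$ is defined for all $F\in\cC$. We claim that
\begin{equation}\label{euler}
\chi\RHom(\Psi y_!\Lambda,\Psi F)=\chi(y^!F).
\end{equation}
Both sides are additive in $F$. The Grothendieck group of $\cC$ is generated by extensions by zero of local systems on orbits, and the decomposition map of each finite group $A(e)$ is surjective. So we may assume that $F$ is the reduction of a complex $\tilde F$ with coefficients in the ring of integers $\cO$ of a finite extension of $\mathbb Q_\ell$.

The complex $\RHom(\Psi y_!\cO,\Psi\tilde F)$ has finitely generated cohomology groups and bounded reduction, so it is perfect. Thus the left side of \eqref{euler} is unchanged on replacing $\Lambda$ and $F$ by $\Ql$ and $\tilde F\otimes\Ql$. The same holds for the right side. Over $\Ql$ the two sides agree, because $\Psi$ is fully faithful. This proves \eqref{euler}.

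For $F=IC(\rc,\cL)$ and $y\in\rc$, the right side of \eqref{euler} is $\pm\operatorname{rank}\cL$. Hence $\Psi F\neq0$.
\end{proof}

Let $\cC'$ (resp.\ $\cC''$) be the triangulated subcategory of $\cC$ generated by the series of the cuspidal data with $p\nmid f(L)$ (resp.\ $p\mid f(L)$).

\begin{corollary}\label{kernel}
We have $\cK=\cC''$.
\end{corollary}
\begin{proof}
As $\Psi$ is t-exact, $\cK$ is generated by the simple perverse sheaves it contains. If $p\mid f(L)$, then $\Psi F_L=0$ by \ref{ss-reduce} and Proposition \ref{vanish}. Otherwise $\Psi F_L\neq0$, by Proposition \ref{equiv} for $L$. Now apply \eqref{series}.
\end{proof}

\subsection{}
It remains to show that there are no extensions between $\cC'$ and $\cC''$.

\begin{proposition}\label{split}
We have $\cC=\cC'\oplus\cC''$.
\end{proposition}
\begin{proof}
Throughout the proof, $L$ runs over the Levi subgroups with $p\nmid f(L)$. Let $\cC_1$ be the thick subcategory of $\cC$ generated by the $\ind_L(\cC_L)$. The functors $\res_L$ and $\lres_L$ send $\cK$ to $\cK_L$, which is zero by Proposition \ref{equiv}. So $\cC_1$ is both left and right orthogonal to $\cK$. By Proposition \ref{quotient}, $\Psi$ is bijective on morphisms with source in $\cC_1$. In particular $\Psi\cC_1$ is a thick subcategory of $\cD$. It contains all $\ind_L(\cD_L)$.

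For $M\in\cD$ consider the counit $\bigoplus_L\ind_L\res_LM\to M$. If $M$ is perverse, this map is surjective. Indeed, its cokernel is killed by every $\res_L$, and by Proposition \ref{quotient} (ii) and Corollary \ref{kernel} no simple perverse sheaf in $\cD$ has this property. By t-exactness, for any $M$ the counit is surjective on all perverse cohomology objects. So if $M$ lies in perverse degrees $\leq d$, the cone of the counit lies in degrees $\le d-1$. Iterating, we find for each $n$ a map $M\to M_n$ with fibre in $\Psi\cC_1$ and with $M_n$ in perverse degrees $\le d-n$.

Let $C\in\cC$ be small and take $M=\Psi C$. There are finitely many simple perverse sheaves in $\cD$, so Lemma \ref{small} (i) gives $\Hom(M,M_n)=0$ for $n$ large. Then $M$ is a direct summand of the fibre of $M\to M_n$, and so $M\cong\Psi C_1$ with $C_1\in\cC_1$. This isomorphism lifts to a map $C_1\to C$ whose cone $C_2$ lies in $\cK$. As $\Hom(C_2,C_1[1])=0$, we get $C\cong C_1\oplus C_2$.

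Now let $F'\in\cC'$ and $F''\in\cC''$ be simple perverse sheaves, and let $m$ be an integer. Choose $C\to F'$ as in Lemma \ref{small} (ii), with $n>|m|+1$, and write $C=C_1\oplus C_2$ as above. Then $\tau_{>-n}C\cong F'$ is simple and not in $\cK$. Hence $\tau_{>-n}C_1\cong F'$, and
\[
\Ext^m(F',F'')=\Ext^m(C_1,F'')=0.
\]
Verdier duality preserves $\cK$, so it permutes the simple perverse sheaves in $\cC'$ and those in $\cC''$. Therefore $\Ext^m(F'',F')=0$ as well.
\end{proof}

\subsection{}
Propositions \ref{quotient} and \ref{split} and Corollary \ref{kernel} together prove the main result.

\begin{theorem}\label{main}
Let $G$ be any connected reductive group, $p$ any prime, $V=\Lg$ or $\Lg^*$, and $\Lambda=\Ql$ or $\Fl$ with $\ell\neq p$. The equivariant derived category of the complex nilpotent cone is the direct sum $\cC'\oplus\cC''$. The functor $\Psi$ vanishes on $\cC''$ and restricts to a t-exact equivalence
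\[
\cC'\xrightarrow{\ \sim\ }D([\cN_{V,\tk}/G_\tk]).
\]
It commutes with Verdier duality and with parabolic induction and restriction.
\end{theorem}

\begin{corollary}\label{gsc}
If $p\mid f(G)$, there is no cuspidal simple perverse sheaf on $\cN_{V,\tk}$. Otherwise $\Psi$ gives a bijection between the cuspidal sheaves in characteristic $0$ and those on $\cN_{V,\tk}$. In general there is a bijection
\[
\fA_V\ \longleftrightarrow\bigsqcup_{(L,F_L),\ p\nmid f(L)}\Irr\Lambda[N_G(L)/L],
\]
under which the part indexed by $(L,F_L)$ consists of the simple quotients of $\ind_L\Psi F_L$.
\end{corollary}
\begin{proof}
If $p\nmid f(L)$, then $\Hom(\ind_L\Psi F_L,\Psi F)=\Hom(\ind_LF_L,F)$ for $F\in\cC$, by adjunction and Proposition \ref{equiv} for $L$. So $\Psi$ maps the series of $(L,F_L)$ bijectively onto the set of simple quotients of $\ind_L\Psi F_L$. By the theorem these sets partition $\fA_V$. Their members are cuspidal exactly when $L=G$. Now apply the correspondence over $\bC$ recalled in \ref{ss-ind}.
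\end{proof}

\begin{corollary}\label{classical}
Let $p=2$ and let $G$ be almost simple of type $B$, $C$ or $D$.

$\mathrm{(i)}$ If $\Lambda=\Ql$, every simple perverse sheaf in $\cD$ is a summand of the Springer sheaf, and $\fA_V$ is in bijection with $\Irr W$.

$\mathrm{(ii)}$ If $\Lambda=\Fl$, then $\fA_V$ is in bijection with $\bigsqcup_L\Irr\Lambda[N_G(L)/L]$. Here $L$ runs over the conjugacy classes of Levi subgroups all of whose simple factors have type $A_{m-1}$ with $m$ a power of $\ell$.
\end{corollary}
\begin{proof}
If $f(L)$ is odd, all simple factors of $L$ have type $A_{m-1}$ with $m$ odd. In characteristic $0$ the component group of the centre of $L$ is a quotient of the centre of $G$, so it is a $2$-group. The centre of each factor $SL_m$ therefore acts trivially on $F_L$. Thus the possible $F_L$ are the external products of cuspidal sheaves for the groups $GL_m$. For $\Ql$ such a sheaf exists only if $m=1$ \cite{Lu1}. For $\Fl$ it exists exactly when $m$ is a power of $\ell$, and it is then unique \cite{AHJR1}. Now apply Corollary \ref{gsc}. In (i), the Springer sheaf $\ind_T\Lambda$ is semisimple by the decomposition theorem.
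\end{proof}

\begin{corollary}\label{dual}
$\mathrm{(i)}$ The equivariant derived categories of the nilpotent cones of $\Lg_\tk$ and $\Lg_\tk^*$ are related by a t-exact equivalence. If $p\nmid f(G)$, in particular for every $p$ in types $G_2$, $F_4$ and $E_8$, both are equivalent to the category over $\bC$.

$\mathrm{(ii)}$ For a connected reductive group $G$ over $\Fq$, there are as many nilpotent $G(\Fq)$-orbits in $\Lg(\Fq)^*$ as in $\Lg(\Fq)$.
\end{corollary}
\begin{proof}
The category $\cC'$ does not depend on $V$, so (i) follows from the theorem and Proposition \ref{equiv}.

For (ii), take $\tk=\bar{\mathbb F}_q$ and $\Lambda=\Ql$. By Lang's theorem, each number equals the number of Frobenius fixed points on the corresponding set $\fA_V$. Lift $G$ to a reductive group scheme over the Witt vectors of $\Fq$, and choose the invariant form over the fraction field of that ring. An automorphism of $K$ extending the Frobenius automorphism of $R$ then acts on $\cC$, compatibly with both functors $\Psi$. So the bijection $\fA_\Lg\to\fA_{\Lg^*}$ given by the theorem commutes with Frobenius.
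\end{proof}

\begin{remark}
The equivalences need not match orbits with orbits. In type $F_4$ with $p=2$ there are $22$ nilpotent orbits in $\Lg$ and $18$ in $\Lg^*$ (\cite{Sp1,X4}), against $16$ over $\bC$. Our method does not name the orbit which supports a given $\Psi F$. For $\Ql$-coefficients, explicit descriptions of the Springer correspondence in bad characteristic are in \cite{Sp1,HS,X3,X5}.
\end{remark}

\end{document}
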